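\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\up}[1]{\left\lceil #1 \right\rceil}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Div}{div}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{MainThm}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
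\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Effective gaps for log canonical thresholds]{Effective gaps and uniform $\m$-adic constancy \\ for log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective form of the ascending chain condition for log canonical thresholds on smooth complex varieties. In dimension $n$, a threshold that lies below a rational number with denominator $b$ does so by more than $(12nb\log_2(4nb))^{-2^n}$. The exponent $2^n$ is optimal, and the gap below $1$ has the doubly exponential decay predicted by Koll\'ar. As an application, we give an explicit order of vanishing, depending only on the dimension, beyond which perturbations do not affect whether a hypersurface is log canonical.
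\end{abstract}

\maketitle

\section{Introduction}

Let $\fa=(f_1,\ldots,f_s)$ be a nonzero ideal vanishing at a point $x$ of a smooth complex variety. Its log canonical threshold $\lct_x(\fa)$ is the supremum of the exponents $t$ for which $(\sum |f_i|^2)^{-t}$ is integrable near $x$. This is a positive rational number, and small values indicate bad singularities; see \cite{Kol97} for a survey. This paper concerns the set $\cT_n$ of all thresholds that occur on smooth varieties of dimension $n$. The elements of $\cT_n$ that are at most $1$ are exactly the thresholds of hypersurfaces.

Shokurov conjectured that log canonical thresholds in a fixed dimension satisfy the ascending chain condition (ACC) \cite{Sho92}. For $\cT_n$ this was proved by de Fernex, Ein, and Musta\c{t}\u{a} \cite{dFEM10}, following \cite{dFM09, Kol08}, and the general case is due to Hacon, McKernan, and Xu \cite{HMX14}. It follows that
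\[ \gap_n(\lambda) := \inf\{\lambda - c : c\in \cT_n,\ c<\lambda\} \]
is positive for every $\lambda>0$. These gaps can be extremely small. Given a positive integer $b$, set $\sigma_0(b)=b$ and $\sigma_{j+1}(b)=\sigma_j(b)(\sigma_j(b)+1)$. Then
\begin{equation}\label{sylvester: e}
\lct_0\big(x_1^{\sigma_0(b)+1},\ldots,x_n^{\sigma_{n-1}(b)+1}\big)=\sum_{j=0}^{n-1}\frac{1}{\sigma_j(b)+1}=\frac1b-\frac{1}{\sigma_n(b)}.
\end{equation}
For $b=1$ these are the numbers $\frac12,\frac56,\frac{41}{42},\frac{1805}{1806},\ldots$, and Koll\'ar proposed that they are extremal \cite[\S 8]{Kol97}, \cite{Kol08}.

\begin{conjecture}\label{Kollar: C}
For every $n\geq 1$, we have $\gap_n(1)=1/\sigma_n(1)$.
\end{conjecture}

Conjecture \ref{Kollar: C} holds for $n\leq 3$ \cite{Kol94, Kol97}, and further explicit estimates in low dimension come from the birational geometry of threefolds \cite{BL23}. In arbitrary dimension, the proofs of the ACC cited above argue by contradiction with infinite sequences, and yield no estimate. As far as we know, even the following weaker problem has remained open, already for $\lambda=1$.

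\begin{problem}[Effective ACC]\label{effective: Q}
Find an explicit positive lower bound for $\gap_n(\lambda)$, valid for all $n$ and all rational $\lambda$. Can the gaps decay faster than doubly exponentially in $n$?
\end{problem}

Our approach comes from prime characteristic. Hern\'andez, N\'u\~nez-Betancourt, and Witt \cite{HNW18} proved, with explicit constants, that the $F$-pure threshold of an isolated singularity is locally constant in the $\m$-adic topology. They observe that the colength of the Jacobian ideal bounds the number of $F$-jumping numbers modulo $\ZZ$. As these numbers are stable under multiplication by $p$, the colength also bounds their denominators. A continuity estimate then forces nearby thresholds to coincide. In characteristic zero, the Milnor number bounds the number of eigenvalues of the monodromy, and Galois conjugation takes the place of multiplication by $p$. A single application of this principle does not suffice here, since Problem \ref{effective: Q} places no bound on the Milnor number. We apply it instead to each member of a flag of linear subspaces. This solves Problem \ref{effective: Q}.

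\begin{MainThm}[cf.\ Theorem \ref{gap: T} and Corollary \ref{madic: C}]
Let $\lambda=a/b$, where $a$ and $b$ are positive integers, and set $\Gamma(n,b)=12nb\log_2(4nb)$.
\begin{enumerate}
\item If $c\in\cT_n$ and $c<\lambda$, then $\lambda-c>a\cdot\Gamma(n,b)^{-2^n}$.
\item On a smooth variety of dimension $n$, whether $\lct_x(\fa)\geq\lambda$ depends only on $\fa+\m_x^N$, for any $N\geq n\cdot \Gamma(n,b)^{2^n}$.
\end{enumerate}
\end{MainThm}

\begin{remark}
We have $\sigma_n(b)\geq b^{2^n}$ and $\sigma_n(1)\geq 2^{2^{n-1}}$. Comparing the Theorem with \eqref{sylvester: e} therefore gives
\[ \lim_{b\to\infty}\frac{-\log \gap_n(1/b)}{\log b}=2^n \quad\text{and}\quad \log_2\log_2\frac{1}{\gap_n(1)}=n+O(\log\log n). \]
Thus the exponent $2^n$ is optimal, and $\gap_n(1)$ decays at the doubly exponential rate that Conjecture \ref{Kollar: C} predicts. We do not prove the exact value asserted in that conjecture.
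\end{remark}

The proof rests on two estimates. Proposition \ref{denominator: P} approximates a threshold from below by a rational number whose denominator is controlled by a $k$-dimensional linear section of the ideal. Proposition \ref{multiplicity: P} shows that if the error bound in this approximation is not small, then a $(k+1)$-dimensional section is also under control. The resulting recursion resembles those for Egyptian fractions \cite{Cur22} and lattice simplices \cite{Hen83}. Bounding a denominator by applying Euler's function to the order of an eigenvalue is a familiar step in the canonical bundle formula \cite{FM00}. Our proof of Proposition \ref{multiplicity: P} borrows the diagonal argument of \cite{DEL00} and the use of fiber products in \cite{Vie83}. The Theorem also yields an explicit gap for pairs on local complete intersections (Corollary \ref{lci: C}).

\begin{notation}
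All varieties are defined over $\CC$. We write $\den(\gamma)$ for the least positive denominator of $\gamma\in\QQ$, and $\varphi$ for Euler's function. The ideal of the origin in an affine space is denoted by $\m$, and $e(\fc)$ is the Hilbert--Samuel multiplicity of an $\m$-primary ideal $\fc$.
\end{notation}

\section{Preliminaries}

\subsection{Denominators of rational numbers}

Our estimates bound $\varphi(\den(\gamma))$, and the next lemma converts them into bounds for $\den(\gamma)$.

\begin{lemma}\label{totient: L}
If $q$ is a positive integer and $\varphi(q)\leq M$, then $q\leq M\log_2(4M)$.
\end{lemma}

\begin{proof}
Let $p_1<\cdots<p_s$ be the primes dividing $q$, so that $p_i\geq i+1$. Then $q/\varphi(q)=\prod p_i/(p_i-1)\leq s+1$, while $M\geq\varphi(q)\geq s!\geq 2^{s-1}$.
\end{proof}

\subsection{Log canonical thresholds and multiplier ideals}

Our references are \cite{KM98} and \cite[Chapter 9]{Laz04}. A \emph{divisorial valuation} on a smooth variety $X$ is a positive integer multiple $u=\nu\ord_E$, where $E$ is a prime divisor on a smooth variety $Y$ with a birational morphism to $X$. Its \emph{log discrepancy} is $A_X(u)=\nu(1+\ord_E K_{Y/X})$. The restriction of $u$ along a dominant morphism is either trivial or divisorial. The threshold $\lct_x(\fa)$ is the minimum of $A_X(E)/\ord_E(\fa)$ over all $E$ whose center contains $x$, and a divisor attaining this minimum is said to \emph{compute} it.

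\begin{remark}\label{facts: R}
We use the following standard facts about nonzero ideals on a smooth variety $X$ of dimension $n$.
\begin{enumerate}
\item\label{multiplier: i} A regular function $g$ lies in the multiplier ideal $\cJ(X,\fa^t)$ if and only if $u(g)+A_X(u)>t\,u(\fa)$ for all divisorial $u$. Equivalently, $|g|^2(\sum|f_i|^2)^{-t}$ is locally integrable, where the $f_i$ generate $\fa$ \cite[\S 9.3]{Laz04}.
\item\label{restriction: i} If $Z\subseteq X$ is a smooth subvariety and $\fa\cO_Z\neq 0$, then $\cJ(Z,(\fa\cO_Z)^t)\subseteq\cJ(X,\fa^t)\cO_Z$ \cite[\S 9.5]{Laz04}.
\item\label{connected: i} Let $\Delta$ be an effective $\QQ$-divisor on $X$ and $\pi$ a log resolution of $(X,\Delta)$. The union of the divisors on this resolution with $A_X(E)\leq\ord_E\Delta$ is connected in a neighborhood of each fiber of $\pi$. This is the Koll\'ar--Shokurov connectedness theorem \cite[Theorem 5.48]{KM98}.
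\item\label{continuity: i} If $\fa,\fb\subseteq\m_x$ and $\fa+\m_x^N=\fb+\m_x^N$, then $|\lct_x(\fa)-\lct_x(\fb)|\leq n/N$ \cite{DK01, dFM09}.
\end{enumerate}
\end{remark}

\begin{lemma}\label{primary: L}
For every $c\in\cT_n$, there are an integer $1\leq m\leq n$, an $\m$-primary ideal $\fa\subseteq\CC[x_1,\ldots,x_m]$ with $\lct_0(\fa)=c$, and a divisor $E$ computing this threshold, such that $\fa=\{g:\ord_E(g)\geq\ord_E(\fa)\}$.
\end{lemma}

\begin{proof}
Write $c=\lct_x(\fa)$, and let $Z$ be the center of a divisor computing $c$. Shrink the ambient variety so that it is affine and the threshold of $\fa$ is at least $c$ everywhere. Now cut by $\dim Z$ general hyperplanes. By Bertini's theorem on a log resolution, we obtain an ideal on a smooth variety of dimension $m=n-\dim Z$ whose threshold at some point is $c$, and is computed by a divisor centered at that point. Adding a high power of the maximal ideal leaves this threshold unchanged. Using \'etale coordinates, we may thus assume that $\fa$ is an $\m$-primary ideal of $\CC[x_1,\ldots,x_m]$. If $E$ computes its threshold, then $\{g:\ord_E(g)\geq\ord_E(\fa)\}$ contains $\fa$ and has the same order along $E$. Its threshold is therefore $c$, and is computed by $E$.
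\end{proof}

\begin{lemma}\label{product: L}
Let $W=\Aff^k\times\Aff^1$ and $Z=\Aff^k\times\Aff^k\times\Aff^1$, and let $x$ be the coordinate on $\Aff^1$. Let $u$ be a divisorial valuation on $Z$ with $u(x)>0$, and let $u_1,u_2$ be its restrictions along the two projections $Z\to W$. Then
\[ A_Z(u)\geq A_W(u_1)+A_W(u_2)-u(x). \]
\end{lemma}

\begin{proof}
For a divisorial valuation $w=\nu\ord_E$, let $\Lambda_w$ be the stalk of $\Omega^1(\log E)$ at the generic point of $E$. It is a free module over the valuation ring, spanned by the forms $dg/g$. If the standard volume form is $h$ times a generator of $\det\Lambda_w$, then the log discrepancy of $w$ is $w(h)$.

Let $dy$ and $dy'$ be the volume forms of the two copies of $\Aff^k$. The form $dx/x$ has nonzero residue, so it is part of a basis of each $\Lambda_{u_i}$. Hence
\[ dy\wedge\frac{dx}{x}=h_1\,\omega_1\wedge\frac{dx}{x}\quad\text{and}\quad dy'\wedge\frac{dx}{x}=h_2\,\omega_2\wedge\frac{dx}{x}, \]
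with $\omega_i\in\bigwedge^k\Lambda_{u_i}$ and $u(h_i)=A_W(u_i)-u(x)$. It follows that $dy\wedge dy'\wedge dx/x=h_1h_2\,\omega_1\wedge\omega_2\wedge dx/x$. Since $\Lambda_{u_i}\subseteq\Lambda_u$, we conclude that $A_Z(u)-u(x)\geq u(h_1)+u(h_2)$.
\end{proof}

\subsection{Milnor numbers and monodromy}

For a polynomial $f$ vanishing at the origin, let $J(f)$ be the ideal of the local ring at the origin generated by the partial derivatives of $f$. Its colength is the Milnor number $\mu(f)$. The next lemma is a form of Teissier's idealistic Bertini theorem; compare \cite{Tei73}.

\begin{lemma}\label{Milnor: L}
If $f$ is a general linear combination of generators of an $\m$-primary ideal $\fc\subseteq\CC[y_1,\ldots,y_k]$, then $\mu(f)\leq e(\fc)$.
\end{lemma}

\begin{proof}
On a log resolution $Y$ of $\fc$, the divisor of $f$ is the divisor of $\fc$ plus a smooth divisor transversal to it. Near a point over the origin, there are thus analytic coordinates in which $\fc\cO_Y$ is generated by a monomial $w^d$ involving $w_1$, and either $f$ is a unit times $w^d$, or $f=w_0w^d$ for a further coordinate $w_0$. In the first case $w_1\partial f/\partial w_1$ generates $\fc\cO_Y$ at the point, and in the second $\partial f/\partial w_0$ does. By the chain rule, $\fc\cO_Y\subseteq J(f)\cO_Y$ over a neighborhood of the origin, so $\fc$ lies in the integral closure of $J(f)$. Therefore $J(f)$ is either the unit ideal or a parameter ideal, and in the latter case $\mu(f)=e(J(f))\leq e(\fc)$.
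\end{proof}

The following lemma is our substitute for the bound on denominators in \cite[\S 3]{HNW18}. The link it uses between fiber integrals and monodromy is well known; see, e.g., \cite{Var82, EFM18}.

\begin{lemma}\label{monodromy: L}
Let $Y_z\subseteq\PP^k$ be a holomorphic family of hypersurfaces over a disc. Suppose that $Y_z$ is smooth for $z\neq0$, and that $Y_0$ is smooth away from one point, where its Milnor number is $\mu$. Let $\eta_z$ be a holomorphic $(k-1)$-form on $Y_z$, depending holomorphically on $z\neq0$. If
\[ \lim_{z\to0}\frac{\log\int_{Y_z}|\eta_z|^2}{\log|z|^2}=\gamma\in\QQ, \]
then $\varphi(\den(\gamma))\leq\max\{1,\mu\}$.
\end{lemma}

\begin{proof}
Let $T$ be the monodromy on $H^{k-1}(Y_z,\QQ)$, which is quasi-unipotent, and let $\mathcal N$ be the logarithm of its unipotent part. Choose a basis of multivalued flat sections $v_j$ that are generalized eigenvectors, with eigenvalues $\exp(-2\pi i\alpha_j)$. The sections $\tilde v_j=z^{\alpha_j}\exp(-\mathcal N\log z/2\pi i)v_j$ form a single-valued frame, so $[\eta_z]=\sum h_j(z)\tilde v_j$ with $h_j$ holomorphic on the punctured disc.

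By Schmid's estimates \cite[Theorem 6.6]{Sch73}, on each angular sector the Hodge norms of flat sections of this variation of Hodge structure, and of its dual, grow at most like a power of $-\log|z|$. Hence the Hodge norm of $[\eta_z]$ agrees with $\max_j|h_j(z)||z|^{\alpha_j}$ up to such powers. The square of this norm is a constant times $\int_{Y_z}|\eta_z|^2$. It follows that the $h_j$ are meromorphic and that $\gamma=\min_j(\ord_0h_j+\alpha_j)$. Thus $\exp(-2\pi i\gamma)$ is an eigenvalue of $T$. As $T$ is defined over $\QQ$, so are all $\varphi(\den(\gamma))$ of its Galois conjugates.

Finally, the vanishing cycle sequence embeds the cokernel of $H^{k-1}(Y_0,\QQ)\to H^{k-1}(Y_z,\QQ)$ into the reduced cohomology of the Milnor fiber, which has dimension $\mu$ (see, e.g., \cite{Loo84}). The image of this map is fixed by $T$, so at most $\mu$ eigenvalues of $T$ differ from $1$.
\end{proof}

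\section{Approximations}\label{approx: S}

Throughout this section, $X=\Aff^n$ and $R=\CC[x_1,\ldots,x_n]$. We fix an $\m$-primary ideal $\fa$ with $c=\lct_0(\fa)<1$, and a divisor $E$ computing $c$. We set $d=\ord_E(\fa)$, so that $A_X(E)=cd$, and we assume that
\[ \fa=\{g\in R:\ord_E(g)\geq d\}. \]

\begin{definition}\label{theta: D}
Let $V\subsetneq X$ be a linear subspace, and let $B=X/V$. The restriction of $\ord_E$ to $\CC(B)$ has the form $\nu\ord_F$, where $F$ is a prime divisor over $B$ centered at the origin. We set
\[ \theta(V)=\frac{\nu A_B(F)}{d}>0. \]
In particular, $\theta(0)=c$. We also set $\theta(X)=0$. For a nonzero subspace $V$ we write $e(V)=e(\fa\cO_V)$, and we set $e(0)=1$.
\end{definition}

Given a proper subspace $V$, we always write $k=\dim V$ and $r=n-k$. We choose a linear splitting $X=V\times B$, and coordinates $y=(y_1,\ldots,y_k)$ on $V$.

\subsection{Restriction to a curve in the base}

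Let $F'$ be any prime divisor over $B$ centered at the origin. Choose a birational morphism $B'\to B$, not necessarily proper, with the following properties: $B'$ is smooth, $F'$ is a smooth divisor on $B'$ and is the set-theoretic preimage of the origin, $B'\setminus F'\to B$ is an open immersion, and there is a smooth morphism $B'\to S$ of relative dimension one that is \'etale on $F'$. A small neighborhood of a general point of $F'$ will do.

A \emph{general transversal} to $F'$ is a neighborhood $C$ of a general point $o\in F'$ in the fiber of $B'\to S$ through $o$. We choose $C$ so that $C\cap F'=\{o\}$ and the ideal of $o$ is generated by a function $\tau$. When $B'$ is the blowup of the origin and $S=\PP^{r-1}$, we take $C$ to be a general line through the origin of $B$.

\begin{lemma}\label{curve: L}
Let $C$ be a general transversal to $F'$, and set $W=V\times C$. Every divisorial valuation $u$ on $W$ satisfies
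\begin{equation}\label{sublc: e}
A_W(u)+(A_B(F')-1)\,u(\tau)\geq c\,u(\fa\cO_W).
\end{equation}
If $F'$ is the divisor $F$ of Definition \ref{theta: D}, then equality holds for some prime divisor $E_0$ over $W$ with $\ord_{E_0}(\tau)=\nu$ and $\ord_{E_0}(\fa\cO_W)=d$.
\end{lemma}

\begin{proof}
Let $X'=V\times B'$, so that $K_{X'/X}=(A_B(F')-1)(V\times F')$. Every divisorial valuation $w$ on $X'$ satisfies
\[ A_{X'}(w)+(A_B(F')-1)\,w(V\times F')=A_X(w)\geq c\,w(\fa). \]
Let $Y\to X'$ be a log resolution of $\fa\cO_{X'}$ and $V\times F'$. By generic smoothness over $S$, it restricts to a log resolution over $W$, and the coefficients of the relative canonical divisor, of $\fa$, and of $V\times F'$ are preserved. Thus \eqref{sublc: e} holds for the divisors on a log resolution, and hence for all $u$. If $F'=F$, then $E$ has a center on $X'$, and we may assume that it appears on $Y$. Since $E$ dominates $F$, we may take for $E_0$ a component of its fiber over $o$.
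\end{proof}

\subsection{Bounds for multiplicities}

We first produce functions of low order at the origin that vanish to high order along $E$.

\begin{proposition}\label{multiplicity: P}
Let $V\subsetneq X$ be a subspace, and let $V'\supseteq V$ be a general subspace of dimension $k+1$. Let $x$ be a linear form on $V'$ defining $V$. Then there exists $g\in R$ with
\[ g|_{V'}=x^{2r-1}\quad\text{and}\quad\ord_E(g)\geq\theta(V)\,d. \]
\end{proposition}

\begin{proof}
Consider the affine space $X^{(2)}=X\times_BX=V\times V\times B$, and let $\fc=\fa_1\fa_2$ be the product of the pullbacks of $\fa$ along its two projections to $X$. Write $V'=V\times L$, where $L$ is a general line through the origin of $B$, and let $Z=V\times V\times L$. Fix a rational number $0<t<c$ with $2(c-t)d<1$.

We claim that $x^{2r-1}\in\cJ(Z,(\fc\cO_Z)^t)$. Let $u$ be a divisorial valuation on $Z$. The inequality in Remark \ref{facts: R} \eqref{multiplier: i} is clear if $u(\fc)=0$. Otherwise $u(x)>0$, because $\fa$ is $\m$-primary. The exceptional divisor of the blowup of the origin of $B$ has log discrepancy $r$. By Lemma \ref{curve: L}, the two restrictions $u_i$ of $u$ to $V'$ therefore satisfy $A_{V'}(u_i)+(r-1)u(x)\geq c\,u(\fa_i)$. Lemma \ref{product: L} now gives
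\[ A_Z(u)+(2r-1)u(x)\geq c\,u(\fc)>t\,u(\fc), \]
which proves the claim. By Remark \ref{facts: R} \eqref{restriction: i}, some polynomial $G\in\cJ(X^{(2)},\fc^t)$ restricts to $x^{2r-1}$ on $Z$. Let $g$ be the restriction of $G$ to the diagonal $X\subseteq X^{(2)}$. Then $g|_{V'}=x^{2r-1}$.

It remains to estimate $\ord_E(g)$. Let $F$ and $\nu$ be as in Definition \ref{theta: D}, and set $\alpha=A_B(F)$. Take smooth models $Y\to B'$ of $X\to B$ on which $E$ and $F$ appear. The map $E\to F$ is smooth at a general point of $E$. We may thus choose analytic coordinates $(w,\xi,\zeta)\in\CC\times\CC^{r-1}\times\CC^k$ on a small polydisc around such a point, in which $E=\{w=0\}$ and the map to $B'$ is $(w^\nu,\xi)$. On this polydisc, $\fa\cO_Y=(w^d)$, and the map to $X=V\times B$ has the form
\[ (w,\xi,\zeta)\mapsto\big(y(w,\xi,\zeta),\ \psi(w,\xi)\big). \]
It is injective where $w\neq0$. Up to units, its Jacobian is $w^{cd-1}$ and the Jacobian of $\psi$ is $w^{\nu\alpha-1}$. Hence $\det(\partial y/\partial\zeta)$ is a unit times $w^{cd-\nu\alpha}$. Now consider the map to $X^{(2)}$ given by
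\[ \Phi(w,\xi,\zeta,\zeta')=\big(y(w,\xi,\zeta),\ y(w,\xi,\zeta'),\ \psi(w,\xi)\big). \]
It is injective where $w\neq0$, its Jacobian is a unit times $w^{2cd-\nu\alpha-1}$, and it pulls $\fc$ back to $(w^{2d})$. By Remark \ref{facts: R} \eqref{multiplier: i} and a change of variables, the function
\[ |G\circ\Phi|^2\,|w|^{2(2cd-\nu\alpha-1)-4td} \]
is locally integrable. Therefore $\ord_w(G\circ\Phi)>\nu\alpha-2(c-t)d>\nu\alpha-1$, so $w^{\nu\alpha}$ divides $G\circ\Phi$. Setting $\zeta'=\zeta$ shows that $\ord_E(g)\geq\nu\alpha=\theta(V)d$.
\end{proof}

\begin{corollary}\label{flag: C}
There is a flag of subspaces $0=V_0\subsetneq V_1\subsetneq\cdots\subsetneq V_n=X$ such that
\[ e(V_k)\leq\prod_{j=0}^{k-1}2n\up{1/\theta(V_j)}\quad\text{for all }0\leq k\leq n. \]
\end{corollary}

\begin{proof}
Choose $V_{j+1}\supseteq V_j$ and $g_{j+1}\in R$ successively by Proposition \ref{multiplicity: P}. The power $h_{j+1}=g_{j+1}^{\up{1/\theta(V_j)}}$ has order at least $d$ along $E$, so it lies in $\fa$. Its restriction to $V_{j+1}$ is a power of a linear form defining $V_j$, with exponent at most $2n\up{1/\theta(V_j)}$. Let $\ell_j$ be the length of $\cO_{V_j,0}/(h_1,\ldots,h_j)$. Filtering by powers of this linear form gives $\ell_{j+1}\leq 2n\up{1/\theta(V_j)}\ell_j$. In particular, $h_1,\ldots,h_k$ is a system of parameters of the regular ring $\cO_{V_k,0}$, and so $e(V_k)\leq\ell_k$.
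\end{proof}

\subsection{Bounds for denominators}

We now show that $c$ lies within $\theta(V)$ of a rational number whose denominator is controlled by $V$ alone. It is essential for our application that this number does not exceed $c$.

\begin{proposition}\label{denominator: P}
For every subspace $V\subseteq X$, there exists $c_V\in\QQ$ such that
\[ c-\theta(V)\leq c_V\leq c\quad\text{and}\quad\varphi(\den(c_V))\leq e(V). \]
\end{proposition}

\begin{proof}
If $V=0$, take $c_V=0$. If $V=X$, take $c_V=c$. Indeed, since $c<1$, a general linear combination $f$ of generators of $\fa$ has $\lct_0(f)=c$. Then $-c$ is a root of the Bernstein--Sato polynomial of $f$ \cite[Theorem 10.6]{Kol97}, and so $\exp(-2\pi ic)$ is an eigenvalue of the monodromy on the reduced rational cohomology of the Milnor fiber \cite{Mal75}. Hence $\varphi(\den(c))\leq\mu(f)\leq e(\fa)$, by Lemma \ref{Milnor: L}.

From now on, $1\leq k\leq n-1$. Let $F$ and $\nu$ be as in Definition \ref{theta: D}, and set $\alpha=A_B(F)$ and $\beta=c-\theta(V)$. Let $W=V\times C$ and $E_0$ be as in Lemma \ref{curve: L}. The ideal $\fa\cO_W$ vanishes only at $P=(0,o)$, and its restriction to $W_o=V\times\{o\}$ is $\fa\cO_V$.

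\smallskip
\emph{Step 1: A general function.} Let $\pi\colon\widetilde W\to W$ be a log resolution of $\fa\cO_W$ and $W_o$ that is an isomorphism away from $P$, and on which $E_0$ appears. Fix $D>n$ so large that $\m^D\subseteq\fa$ and $\fa$ is generated in degrees at most $D$. Let $f$ be a general element of $\fa$ of degree at most $D$. We regard $f$ as a function on $W$, and write $f_0$ for its restriction to $W_o=V$. By Bertini's theorem and Lemma \ref{Milnor: L}, the following hold:
\begin{enumerate}
\item[(a)] The polynomial $f_0$ has degree $D$, the hypersurface it defines in $\PP^k$ is smooth away from the origin, and $\mu(f_0)\leq e(V)$.
\item[(b)] The divisor of $f$ on $\widetilde W$ is the divisor of $\fa$ plus a smooth divisor $H$. Together, $H$, the exceptional divisors, and the strict transform $\widetilde W_o$ form a reduced simple normal crossings divisor $\sum_iE_i$.
\end{enumerate}
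Set $N_i=\ord_{E_i}(\tau)$, $d_i=\ord_{E_i}(f)$, and $a_i=A_W(E_i)-N_i$. The triple $(a_i,d_i,N_i)$ is $(0,0,1)$ for $\widetilde W_o$ and $(1,1,0)$ for a component of $H$. Every other $E_i$ lies over $P$ and has $N_i>0$. As $(W,W_o)$ is log canonical, all $a_i$ are nonnegative. By \eqref{sublc: e} and the assumption that $c<1$,
\begin{equation}\label{numerical: e}
a_i+\alpha N_i\geq c\,d_i\quad\text{for all }i.
\end{equation}
Equality holds for $E_0$, which has $d_0=d$ and $N_0=\nu$. Thus $a_0=\beta d_0$, and $0\leq\beta<1$.

\smallskip
\emph{Step 2: The number $c_V$ as a slope.} Let $\Sigma$ be the collection of index sets $I$ for which $\bigcap_{i\in I}E_i$ meets $\pi^{-1}(P)$. For $s>0$, define
\[ \Theta(s)=\inf\Big\{\sum_{i\in I}\rho_ia_i\ :\ I\in\Sigma,\ \rho_i\geq0,\ \sum_{i\in I}\rho_i(N_i,d_i)=(1,s)\Big\}. \]
Set $s_0=d/\nu$. We claim that
\begin{equation}\label{sandwich: e}
cs-\alpha\leq\Theta(s)\leq\beta s\quad\text{for }0<s<s_0.
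\end{equation}
The first inequality follows from \eqref{numerical: e}. For the second, apply Remark \ref{facts: R} \eqref{connected: i} to $\Delta=W_o+\beta\Div(f)$. The divisors in question are the $E_i$ with $a_i\leq\beta d_i$. They include $\widetilde W_o$ and $E_0$, but no component of $H$. Hence some chain of such divisors joins $\widetilde W_o$ to $E_0$, with consecutive members meeting over $P$. Along this chain, $d_i/N_i$ starts at $0$ and ends at $s_0$. Therefore $(1,s)$ is a nonnegative combination of the vectors $(N_i,d_i)$ of two consecutive members, and this combination shows that $\Theta(s)\leq\beta s$.

Choose an interval $(s_1,s_0)$, with $s_1>0$, that contains none of the ratios $d_i/N_i$. For $s$ in this interval, the infimum defining $\Theta(s)$ is attained at a vertex of one of finitely many compact polytopes. Such a vertex has exactly two nonzero coordinates, corresponding to vectors $(N_i,d_i)$ on opposite sides of $(1,s)$, and these coordinates are affine functions of $s$ with rational coefficients. Thus $\Theta$ is the minimum of finitely many such functions. After increasing $s_1$, we have
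\[ \Theta(s)=c_Vs+\kappa\quad\text{on }(s_1,s_0) \]
for some $c_V,\kappa\in\QQ$. The two bounds in \eqref{sandwich: e} agree at $s_0$, so $\beta\leq c_V\leq c$.

\smallskip
\emph{Step 3: A one-parameter family.} Choose positive integers $M$ and $N$ such that $N\kappa\in\ZZ$, $M\equiv1\bmod\den(c_V)$, and $M/N\in(s_1,s_0)$. This is possible with $N$ large and divisible. Set
\[ \gamma=N\Theta(M/N)-M. \]
Then $\gamma\equiv c_V\bmod\ZZ$, and $\gamma\leq(\beta-1)M<0$ by \eqref{sandwich: e}. Use $\tau$ as an analytic coordinate on $C$ near $o$. For small $z$, let $Y_z\subseteq\PP^k$ be the hypersurface of degree $D$ with affine equation
\[ f(y,z^N)=z^M. \]
Since $D>k$, the residue $\eta_z$ of $dy_1\wedge\cdots\wedge dy_k/(f(y,z^N)-z^M)$ is a holomorphic relative form wherever this family is smooth. We claim that $Y_z$ is smooth for small $z\neq0$, and that
\begin{equation}\label{asymptotic: e}
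\lim_{z\to0}\frac{\log\int_{Y_z}|\eta_z|^2}{\log|z|^2}=\gamma.
\end{equation}
Granting this, Lemma \ref{monodromy: L} and (a) give $\varphi(\den(c_V))=\varphi(\den(\gamma))\leq e(V)$, as required.

\smallskip
\emph{Step 4: Proof of the claim.} This is a computation in monomial charts, as in \cite{BJ17}. Set $\ell=-\log|z|$. Fix a point of $\pi^{-1}(P)$, and let $I$ index the divisors passing through it. On a small polydisc $U$ around this point, with coordinates $(w_i)_{i\in I}$ and $w'$, the functions $\tau$ and $f$ are units times $\prod w_i^{N_i}$ and $\prod w_i^{d_i}$. Writing $\rho_i=-\log|w_i|$, we have
\[ \sum_{i\in I}\rho_i(N_i,d_i)=\ell\,(N,M)+O(1)\quad\text{on }Y_z\cap U. \]
If $(N,M)$ is not in the closed cone spanned by these vectors $(N_i,d_i)$, then $Y_z\cap U$ is empty for small $z\neq0$.

Suppose that $(N,M)$ is in this cone. As it is proportional to no $(N_i,d_i)$, the cone is two-dimensional and contains $(N,M)$ in its interior. Multiplying two of the $w_i$ by units and shrinking $U$, we may assume that $\tau=\prod w_i^{N_i}$ and $f=\prod w_i^{d_i}$. Then $Y_z\cap U$ is the product of a polydisc in $w'$ and an open subset of a coset of the kernel $K$ of the homomorphism $(\tau,f)\colon(\CC^*)^I\to(\CC^*)^2$. In particular, it is smooth. The form $\eta_z$ is, up to sign, the quotient of
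\[ \frac{dy_1\wedge\cdots\wedge dy_k\wedge d\tau}{f\tau}=(\text{unit})\cdot\prod_{i\in I}w_i^{a_i-d_i}\cdot\bigwedge_{i\in I}\frac{dw_i}{w_i}\wedge dw' \]
by $(df/f)\wedge(d\tau/\tau)$. Hence $|\eta_z|^2$ is comparable, uniformly in $z$, to $\prod|w_i|^{2(a_i-d_i)}$ times the product of Haar measure on the coset and Lebesgue measure in $w'$. Integrating over $w'$ and over the maximal compact subgroup of $K$, we find that $\int_{Y_z\cap U}|\eta_z|^2$ is comparable to
\[ \int_{\Pi_\ell}\exp\Big(-2\sum_{i\in I}(a_i-d_i)\rho_i\Big)\,d\rho. \]
Here $\Pi_\ell$ is the set of all $\rho$ with $\sum\rho_i(N_i,d_i)=\ell(N,M)$ and with every $\rho_i$ greater than a fixed positive constant, and $d\rho$ is Lebesgue measure of dimension $|I|-2$.

The compact polytope $\Pi=\{\rho\geq0:\sum\rho_i(N_i,d_i)=(N,M)\}$ contains a point with all coordinates positive. It therefore has dimension $|I|-2$, and the sets $\ell^{-1}\Pi_\ell$ increase to its relative interior. It follows that
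\[ \lim_{z\to0}\frac{\log\int_{Y_z\cap U}|\eta_z|^2}{-2\ell}=\min_{\rho\in\Pi}\sum_{i\in I}(a_i-d_i)\rho_i=\min_{\rho\in\Pi}\sum_{i\in I}a_i\rho_i-M. \]
By the definition of $\Theta$, the right-hand side is at least $\gamma$, with equality at some point of $\pi^{-1}(P)$.

Cover $\pi^{-1}(P)$ by finitely many such polydiscs, including one where equality holds. Their union contains the preimage of a neighborhood of $P$. By (a) and compactness, outside this neighborhood $Y_z$ is smooth for small $z$, and the integral of $|\eta_z|^2$ stays bounded. Since $\gamma<0$, this proves \eqref{asymptotic: e}.
\end{proof}

\begin{example}
Let $\fa$ be the integral closure of $(x_1^{m_1},\ldots,x_n^{m_n})$, where $c=\sum1/m_i<1$, and let $\ord_E$ be the monomial valuation with weights proportional to the $1/m_i$. If $V$ is spanned by the first $k$ coordinate axes, then $e(V)=m_1\cdots m_k$ and $\theta(V)=\sum_{i>k}1/m_i$. The partial sum $\sum_{i\leq k}1/m_i$ has the properties required of $c_V$. Proposition \ref{denominator: P} supplies a replacement for these partial sums when $\fa$ is arbitrary.
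\end{example}

\section{Effective gaps and uniform $\m$-adic constancy}

We begin by combining the estimates of Section \ref{approx: S} into a purely numerical statement.

\begin{lemma}\label{expansion: L}
Let $c\in\cT_n$ with $c<1$. There are an integer $1\leq m\leq n$, rational numbers $c_0,\ldots,c_m$, and numbers $\theta_0,\ldots,\theta_{m-1}>0$ and $\theta_m=0$, such that for all $0\leq k\leq m$,
\[ c-\theta_k\leq c_k\leq c\quad\text{and}\quad\varphi(\den(c_k))\leq M_k:=\prod_{j=0}^{k-1}2n\up{1/\theta_j}. \]
\end{lemma}

\begin{proof}
By Lemma \ref{primary: L}, we are in the setting of Section \ref{approx: S} in some dimension $m\leq n$. Take the flag of Corollary \ref{flag: C}, set $\theta_k=\theta(V_k)$, and let $c_k=c_{V_k}$ be given by Proposition \ref{denominator: P}.
\end{proof}

\begin{theorem}\label{gap: T}
Let $a$ and $b$ be positive integers, and set $\Gamma(n,b)=12nb\log_2(4nb)$. If $c\in\cT_n$ and $c<a/b$, then
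\[ \frac ab-c>a\cdot\Gamma(n,b)^{-2^n}. \]
\end{theorem}

\begin{proof}
Since $\lct_x(\fa^a)=\lct_x(\fa)/a$, we may assume that $a=1$. Then $c<1$, and we use the notation of Lemma \ref{expansion: L}. Set $\delta=1/b-c$ and $q_j=\den(c_j)$. As $c_j\leq c<1/b$, the rational numbers $c_j$ and $1/b$ are distinct. Hence
\begin{equation}\label{spacing: e}
\frac{1}{bq_j}\leq\frac1b-c_j\leq\delta+\theta_j\quad\text{for }0\leq j\leq m.
\end{equation}
Let $k$ be the least index with $\theta_k\leq\delta$, which exists because $\theta_m=0$. By \eqref{spacing: e},
\[ 1/\delta\leq2bq_k\quad\text{and}\quad\up{1/\theta_j}\leq2bq_j\ \text{ for }j<k. \]

Set $Q_j=4nbM_j$. By Lemma \ref{totient: L}, we have $q_j\leq M_j\log_2Q_j$. For $j<k$, it follows that $M_{j+1}\leq4nb\,q_jM_j\leq4nbM_j^2\log_2Q_j$; that is,
\[ Q_{j+1}\leq Q_j^2\log_2Q_j. \]
In particular, $\log_2Q_{j+1}\leq3\log_2Q_j$. The numbers $\Gamma_j=3Q_j\log_2Q_j$ therefore satisfy $\Gamma_{j+1}\leq\Gamma_j^2$ for $j<k$, and $\Gamma_0=\Gamma(n,b)$. We conclude that
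\[ 1/\delta\leq2bM_k\log_2Q_k<\Gamma_k\leq\Gamma(n,b)^{2^k}\leq\Gamma(n,b)^{2^n}.\qedhere \]
\end{proof}

\begin{remark}
Lemma \ref{expansion: L} also recovers the full ACC for $\cT_n$, with no assumption that the limit is rational. Suppose that thresholds $c^{(i)}$ increase strictly to $\lambda$. After dividing by $n+1$, we may assume that $\lambda<1$. Pass to a subsequence along which, for some $k$, the $\theta_j^{(i)}$ with $j<k$ are bounded away from zero, while $\theta_k^{(i)}\to0$. The $c_k^{(i)}$ then have bounded denominators and converge to $\lambda$, so they eventually equal $\lambda$. This contradicts $c_k^{(i)}\leq c^{(i)}<\lambda$.
\end{remark}

The next statement requires no hypothesis on the singular locus, and its bound is independent of the ideals involved.

\begin{corollary}\label{madic: C}
Let $x$ be a point of a smooth variety of dimension $n$, and let $\lambda>0$ be a rational number with denominator $b$. Let $\fa,\fb\subseteq\m_x$ be nonzero ideals with $\fa+\m_x^N=\fb+\m_x^N$ for some $N\geq n\cdot\Gamma(n,b)^{2^n}$. Then $\lct_x(\fa)\geq\lambda$ if and only if $\lct_x(\fb)\geq\lambda$.
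\end{corollary}

\begin{proof}
If $\lct_x(\fa)<\lambda\leq\lct_x(\fb)$, then by Theorem \ref{gap: T} the two thresholds differ by more than $\Gamma(n,b)^{-2^n}\geq n/N$. This contradicts Remark \ref{facts: R} \eqref{continuity: i}.
\end{proof}

Doubly exponential growth of $N$ is unavoidable, even for hypersurfaces and $\lambda=1$. Indeed, for $n\geq2$, the polynomial $f=\sum_{j=1}^{n-1}x_j^{\sigma_{j-1}(1)+1}$ has threshold less than $1$ at the origin, whereas $f+x_n^{\sigma_{n-1}(1)}$ has threshold $1$.

Finally, inversion of adjunction carries the gap over to singular varieties, as it does for the ACC in \cite{dFEM10}.

\begin{corollary}\label{lci: C}
Let $Z$ be a normal local complete intersection variety of dimension $m\geq 1$, and let $\Delta$ be an effective $\QQ$-divisor such that $b\Delta$ is Cartier. Set $\varepsilon=\Gamma(2m,b)^{-4^m}$. If $(Z,(1-\varepsilon)\Delta)$ is log canonical, then so is $(Z,\Delta)$.
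\end{corollary}

\begin{proof}
It suffices to work near a point $x$ in the support of $\Delta$. Embed $Z$ locally in a smooth variety $X$ of dimension $n=m+r$, with ideal $I\subseteq\m_x^2$, and lift an equation of $b\Delta$ to a function $h$ on $X$. By \cite{EM04}, for $t\geq0$ the pair $(Z,t\Delta)$ is log canonical at $x$ if and only if $(X,I^rh^{t/b})$ is, where $I^r=\cO_X$ if $r=0$. In particular, $(X,I^r)$ is log canonical at $x$. Blowing up $x$ gives $2r\leq n$, so $n\leq2m$. Our hypothesis also implies that $\lct_x(I^{rb}h)\geq(1-\varepsilon)/b$. By Theorem \ref{gap: T}, this threshold is at least $1/b$, and so $(Z,\Delta)$ is log canonical at $x$.
\end{proof}

\begin{thebibliography}{dFEM10}

\bibitem[BJ17]{BJ17}
S.~Boucksom and M.~Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. \textbf{4} (2017), 87--139.

\bibitem[BL23]{BL23}
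C.~Birkar and J.~Liu, \emph{On explicit bounds of Fano threefolds}, preprint, 2023.

\bibitem[Cur22]{Cur22}
D.~R. Curtiss, \emph{On Kellogg's Diophantine problem}, Amer. Math. Monthly \textbf{29} (1922), 380--387.

\bibitem[DEL00]{DEL00}
J.-P. Demailly, L.~Ein, and R.~Lazarsfeld, \emph{A subadditivity property of multiplier ideals}, Michigan Math. J. \textbf{48} (2000), 137--156.

\bibitem[dFEM10]{dFEM10}
T.~de~Fernex, L.~Ein, and M.~Musta\c{t}\u{a}, \emph{Shokurov's ACC conjecture for log canonical thresholds on smooth varieties}, Duke Math. J. \textbf{152} (2010), 93--114.

\bibitem[dFM09]{dFM09}
T.~de~Fernex and M.~Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 491--515.

\bibitem[DK01]{DK01}
J.-P. Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 525--556.

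\bibitem[EFM18]{EFM18}
D.~Eriksson, G.~Freixas i Montplet, and C.~Mourougane, \emph{Singularities of metrics on Hodge bundles and their topological invariants}, Algebr. Geom. \textbf{5} (2018), 742--775.

\bibitem[EM04]{EM04}
L.~Ein and M.~Musta\c{t}\u{a}, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. \textbf{126} (2004), 1355--1365.

\bibitem[FM00]{FM00}
O.~Fujino and S.~Mori, \emph{A canonical bundle formula}, J. Differential Geom. \textbf{56} (2000), 167--188.

\bibitem[Hen83]{Hen83}
D.~Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. \textbf{105} (1983), 183--191.

\bibitem[HMX14]{HMX14}
C.~D. Hacon, J.~McKernan, and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. (2) \textbf{180} (2014), 523--571.

\bibitem[HNW18]{HNW18}
D.~J. Hern\'andez, L.~N\'u\~nez-Betancourt, and E.~E. Witt, \emph{Local $\m$-adic constancy of $F$-pure thresholds and test ideals}, Math. Proc. Cambridge Philos. Soc. \textbf{164} (2018), 285--295.

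\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol.~134, Cambridge University Press, 1998.

\bibitem[Kol94]{Kol94}
J.~Koll\'ar, \emph{Log surfaces of general type; some remarks}, Classification of algebraic varieties (L'Aquila, 1992), Contemp. Math., vol.~162, Amer. Math. Soc., 1994, pp.~261--275.

\bibitem[Kol97]{Kol97}
J.~Koll\'ar, \emph{Singularities of pairs}, Algebraic geometry (Santa Cruz, 1995), Proc. Sympos. Pure Math., vol.~62, Amer. Math. Soc., 1997, pp.~221--287.

\bibitem[Kol08]{Kol08}
J.~Koll\'ar, \emph{Which powers of holomorphic functions are integrable?}, preprint, arXiv:0805.0756.

\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Loo84]{Loo84}
E.~J.~N. Looijenga, \emph{Isolated singular points on complete intersections}, London Math. Soc. Lecture Note Ser., vol.~77, Cambridge University Press, 1984.

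\bibitem[Mal75]{Mal75}
B.~Malgrange, \emph{Le polyn\^ome de Bernstein d'une singularit\'e isol\'ee}, Lecture Notes in Math., vol.~459, Springer, 1975, pp.~98--119.

\bibitem[Sch73]{Sch73}
W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Sho92]{Sho92}
V.~V. Shokurov, \emph{Three-dimensional log perestroikas}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{56} (1992), 105--203.

\bibitem[Tei73]{Tei73}
B.~Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque \textbf{7--8} (1973), 285--362.

\bibitem[Var82]{Var82}
A.~N. Varchenko, \emph{Asymptotic Hodge structure in the vanishing cohomology}, Math. USSR-Izv. \textbf{18} (1982), 469--512.

\bibitem[Vie83]{Vie83}
E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math., vol.~1, North-Holland, 1983, pp.~329--353.

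\end{thebibliography}

\end{document}
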